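\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Reduce}{\mathrm{Reduce}}

\title{Replacing Randomness by Nondeterminism in Subquadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jung, and independently Borodin, Cook and Pippenger, proved in the early 1980s that a probabilistic machine with space $S$ and unlimited time can be simulated in deterministic space $O(S^2)$. Much better simulations have since been found for bounded error machines that always halt. Without the halting requirement, it has been open whether any simulation, even a nondeterministic one, can use space $o(S^2)$.

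We show that every such bounded error machine can be simulated in nondeterministic space $O(S^2/\log S)$. The proof approximates the hitting probabilities of an arbitrary Markov chain of size $n$, to relative error $1/n$, in nondeterministic space $O(\log^2 n/\log\log n)$.
\end{abstract}

\section{Introduction}

There are two standard models of space bounded randomized computation \cite{Sak96}. In the first, the machine halts for every outcome of its coins, so that space $S$ implies time $2^{O(S)}$. In the second, which goes back to Gill \cite{Gil77}, time is unrestricted and the machine can wait for events of doubly exponentially small probability. We write $\cl{BPSPACE}(S)$ for the languages decided with two-sided bounded error in the second model.

Both models can be simulated in deterministic space $O(S^2)$, by computing the acceptance probability exactly \cite{Jun81,BCP83}. For halting machines one can exploit the gap between the acceptance probabilities. Saks and Zhou lowered the bound to $O(S^{3/2})$ \cite{SZ99}, Hoza improved it slightly \cite{Hoz21}, and a recent preprint announces the optimal result $\cl{L}=\cl{BPL}$ \cite{Ope26}.

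These simulations do not apply to the second model. Gill showed that its one-sided error version is exactly $\cl{NSPACE}(S)$, so a deterministic simulation in space $o(S^2)$ would improve Savitch's theorem \cite{Sav70}. It is therefore natural to ask how much \emph{nondeterministic} space is needed for two-sided error. To our knowledge, the best bound has remained $O(S^2)$, which makes no use of either the gap or the nondeterminism. For quantum machines the gap is known to be of no help: bounded error quantum logspace with unlimited time equals the unbounded error class $\cl{PL}$ \cite{LNY21}.

\subsection{Main Result}

We show that the quadratic bound can be beaten. Throughout the paper, $S\ge\log n$ is a space constructible function of the input length.

\begin{theorem}\label{thm:main}
$\cl{BPSPACE}(S)\subseteq\cl{NSPACE}(S^2/\log S)$.
\end{theorem}

The saving is a factor of $\log S$. We do not prove that $\cl{BPSPACE}(S)=\cl{NSPACE}(S)$, and that stronger question remains open.

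\subsection{Approximate Counting of Paths}

Underlying Theorem \ref{thm:main} is the problem of estimating the total weight of exponentially many paths to small \emph{relative} error. For polynomial time, Stockmeyer reduced approximate counting to nondeterminism by hashing \cite{Sto83}. A related idea is to estimate a sum by its largest term after a random change of weights. It appears in the work of Barvinok and Samorodnitsky \cite{BS07}, Hazan and Jaakkola \cite{HJ12}, and Ermon, Gomes, Sabharwal and Selman \cite{EGSS13}. We use this idea because a heaviest path can be found in nondeterministic logspace when the logarithms of the weights are small integers.

The closest earlier result that we know of is due to Cheng, Huang and Wu \cite{CHW26}. They approximate $\#\cl{SAC}^1$ functions, and so path counts in acyclic graphs, to small relative error in uniform $\cl{AC}^1$. This does not give a subquadratic space bound, since $\cl{AC}^1$ is not known to lie in nondeterministic space $o(\log^2 n)$. We obtain such a bound for path counts in Corollary \ref{cor:count}.

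\subsection{Overview of the Proof}

We view the machine as a Markov chain on $n$ states and shrink the chain in rounds. A round keeps a random $1/\log^{\Omega(1)}n$ fraction of the states and replaces the excursions between them by single edges. It can be carried out in nondeterministic logspace, and $O(\log n/\log\log n)$ rounds suffice. Shrinking a graph to a sample of its vertices is a familiar tool for reachability \cite{UY91,NSW92}. Here we must also preserve probabilities, including exponentially small ones.

A round has three parts. First, a small set of states may trap the walk for a very long time while containing no sampled state. We remove such traps by an exact local computation. Second, we show that excursions of more than polylogarithmic length can then be discarded. It is not enough that they are rare, since rare transitions may decide the outcome, so we measure their effect on a sum over spanning forests. Third, we add up the short excursions. Heaviest paths under random weights give crude estimates, and these guide an importance sampler that achieves inverse polynomial error.

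The third part uses $O(\log^{4/3}n)$ random bits, too many to store separately for each round. We use the same bits in all rounds, by means of the random rounding technique of Saks and Zhou \cite{SZ99}.

Section \ref{sec:prelim} fixes notation and states the known results that we need. Section \ref{sec:result} contains the proof.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $n$ is assumed to exceed a suitable constant. We write $x\approx_\varepsilon y$ if $(1-\varepsilon)y\le x\le(1+\varepsilon)y$, and apply this notation to matrices entry by entry. For a matrix $P$ and a set $X$, put $P(u,X)=\sum_{v\in X}P(u,v)$.

A language is in $\cl{BPSPACE}(S)$ if some machine with fair coins and work space $O(S)$ accepts its members with probability at least $2/3$ and other strings with probability at most $1/3$. The machine need not halt.

A nondeterministic machine \emph{computes a function} if, given an input and a position, each of its paths either aborts or returns the correct output symbol at that position, and some path does not abort. The class $\cl{FNL}$ consists of the functions of polynomial output length computed in this way in logarithmic space. As $\cl{NL}$ is closed under complement \cite{Imm88,Sze88}, these machines can evaluate $\cl{NL}$ predicates. We compose functions by recomputing intermediate symbols when they are needed. Thus $r$ successive applications of an $\cl{FNL}$ function take space $O(r\log n)$, provided that all intermediate strings have length $n^{O(1)}$.

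Rationals are given as pairs of binary integers. Iterated sums and products, comparison and integer division are computable in logspace \cite{CDL01}.

A \emph{network} is a nonnegative matrix $W$ on a vertex set $V$ with three distinct vertices $s,t,t'$. We call $t$ and $t'$ the \emph{terminals}. Their rows must be zero, and every vertex must have a path of positive entries to a terminal. The \emph{walk} on $W$ moves from a nonterminal $u$ to $v$ with probability $W(u,v)/W(u,V)$. Let $h(W)$ be the probability that the walk from $s$ ends at $t$. A network is \emph{$b$-bit} if its entries are integers less than $2^b$.

For $B\subseteq V$, a \emph{$B$-forest} is a map $F:V\setminus B\to V$ whose iterates lead every vertex to $B$. Its weight is $\prod_u W(u,F(u))$.

\begin{theorem}[{\cite[Chapter 6, \S3]{FW84}}]\label{thm:forest}
Let $W$ be a nonnegative matrix in which every vertex has a path of positive entries to $B$. The probability that the walk from $v$ first enters $B$ at $a$ is the weight of the $B$-forests that lead $v$ to $a$, divided by the weight of all $B$-forests.
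\end{theorem}

For a terminal $a$, let $Z_a(W)$ be the total weight of the $\{t,t'\}$-forests that lead $s$ to $a$. A nonnegative matrix with zero terminal rows is a network exactly when $Z_t+Z_{t'}>0$, and then
\begin{equation}\label{eq:ratio}
h(W)=\frac{Z_t(W)}{Z_t(W)+Z_{t'}(W)}.
\end{equation}

We identify $\mathrm{GF}(2^m)$ with $\{1,\dots,2^m\}$, where $\log n\le m=O(\log n)$. For uniform $\alpha,\beta$, the hash function $f(v)=\alpha v+\beta$ has uniform and pairwise independent values. If $p\in[2^{-m},1]$ is a power of two, we call $\{v\in V:f(v)\le p2^m\}$ a \emph{sample of density $p$}. A sum $Y$ of pairwise independent variables with values in $[0,c]$ has variance at most $c\,\E Y$. Chebyshev's inequality therefore gives
\begin{equation}\label{eq:cheb}
\Pr[Y=0]\le c/\E Y
\qquad\text{and}\qquad
\Pr[Y<\E Y/2]\le 4c/\E Y.
\end{equation}
Finally, we need the hitting property of walks on explicit expanders.

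\begin{theorem}[\cite{AKS87,GG81}]\label{thm:walk}
Let $m,J=O(\log n)$. A uniform string of $O(m+J)$ bits determines, in space $O(\log n)$, a sequence of $J$ strings in $\{0,1\}^{2m}$, each uniformly distributed. Any fixed set of density at most $1/2$ contains all of them with probability at most $2^{-J/2}$.
\end{theorem}

\section{Approximating Hitting Probabilities}\label{sec:result}

Section \ref{sec:algo} gives the algorithm in terms of a single round, and Section \ref{sec:round} constructs that round. Its two subroutines follow in Sections \ref{sec:traps} and \ref{sec:product}.

\subsection{The main algorithm}\label{sec:algo}

\begin{theorem}\label{thm:hit}
Suppose we are given a Markov chain with rational transition probabilities, two states $s,t$, and a number $n$, in unary, that is at least the length of their description. Let $h$ be the probability that the chain started at $s$ ever visits $t$. A rational $\tilde h\approx_{1/n}h$ can be computed in nondeterministic space $O(\log^2n/\log\log n)$.
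\end{theorem}

To deduce Theorem \ref{thm:main}, take the chain of configurations of the machine and merge the accepting configurations into one state $t$. Its description has length at most $n=2^{O(S)}$, and each symbol of it is computable in space $O(S)$. Accept if $\tilde h>1/2$.

The next lemma describes one round. The round takes a short seed $\sigma$ and a long seed $\rho$, and its output is almost always determined by the input network and the short seed.

\begin{lemma}\label{lem:round}
There is an $\cl{FNL}$ function $\Reduce$, which receives $n$ in unary, with the following property. Let $W$ be a $b$-bit network on $V$, where $|V|\le n$ and $\log n\le b\le n^{52}$. Let $\sigma$ and $\rho$ be independent uniform strings of $O(\log n)$ and $O(\log^{4/3}n)$ bits. There is a matrix $W^\sigma$, depending only on $W$ and $\sigma$, on a vertex set $R$ with $\{s,t,t'\}\subseteq R\subseteq V$, such that:
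\begin{enumerate}
\item[(i)] Each vertex other than $s,t,t'$ lies in $R$ with probability at most $(\log n)^{-1/5}$.
\item[(ii)] For all but an $n^{-2}$ fraction of the strings $\sigma$, the matrix $W^\sigma$ is a $(b\log^5n)$-bit network, $h(W^\sigma)\approx_{n^{-2}}h(W)$, and
\[
\Pr_\rho[\Reduce(W,\sigma,\rho)\ne W^\sigma]\le n^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{an $n$-bit network $W_0$ on at most $n$ vertices}
\KwOut{an approximation of $h(W_0)$}
$r:=\lceil 10\log n/\log\log n\rceil$\;
\ForEach{seed $(\rho,\sigma_1,\dots,\sigma_r)$}{
  \For{$j:=1$ \KwTo $r$}{
    $W_j:=\Reduce(W_{j-1},\sigma_j,\rho)$\;
    \If{$W_j$ is not an $n^{52}$-bit network on at most $n$ vertices}{
      replace $W_j$ by a fixed $1$-bit network on $\{s,t,t'\}$\;
    }
  }
  the estimate of this seed is $h(W_r)$ if $W_r$ has three vertices, and $0$ otherwise\;
}
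\Return the median of the estimates\;
\caption{Approximates a hitting probability}\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
We may assume that $s\ne t$ and that $t$ is reachable from $s$. Merge the states that cannot reach $t$ into a new vertex $t'$, and set the rows of $t$ and $t'$ to zero. Multiply all entries by the product of the denominators in the input. This $\cl{FNL}$ computation gives an $n$-bit network $W_0$ on at most $n$ vertices, with $h(W_0)=h$. Run Algorithm \ref{alg:main} on it.

Consider a random seed. Define $W^*_0=W_0$ and $W^*_j=(W^*_{j-1})^{\sigma_j}$, stopping if $\sigma_j$ is one of the exceptions in Lemma \ref{lem:round}(ii). Until then the entries have at most $n(\log n)^{5r}\le n^{52}$ bits, so the lemma continues to apply. There are three ways to fail.
\begin{itemize}
\item The sequence stops. This has probability at most $rn^{-2}$.
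\item It does not stop, but $\Reduce(W^*_{j-1},\sigma_j,\rho)\ne W^*_j$ for some $j$. The matrices $W^*_j$ do not depend on $\rho$, so this also has probability at most $rn^{-2}$.
\item It does not stop, but $W^*_r$ has more than three vertices. By applying (i) in each round, this has probability at most $n(\log n)^{-r/5}\le 1/n$.
\end{itemize}
In all other cases $W_j=W^*_j$ for every $j$, and the estimate is
\[
h(W_r)=\frac{W_r(s,t)}{W_r(s,t)+W_r(s,t')}.
\]
This lies between $(1-n^{-2})^rh$ and $(1+n^{-2})^rh$. Hence more than half of the estimates are within a factor $1\pm1/n$ of $h$, and so is their median.

A seed has $O(\log^{4/3}n+r\log n)=O(r\log n)$ bits. The networks are never stored. The test in the inner loop is an $\cl{NL}$ predicate, and it keeps every $W_j$ of length $n^{O(1)}$. So any symbol of the estimate of a stored seed can be computed in space $O(r\log n)$. To find the median, we try each seed and count the seeds with a smaller estimate, breaking ties by seed. This needs two seeds and one counter. The total space is $O(r\log n)=O(\log^2n/\log\log n)$.
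\end{proof}

\subsection{Shrinking the network}\label{sec:round}

We may take $b$ to be the least integer, at least $\log n$, for which $W$ is $b$-bit. Let $p$ be the largest power of two that is at most $(\log n)^{-1/4}$. Let $J=\lceil14\log n\rceil$, and let $p'$ be the largest power of two that is at most $p/J$. Set
\[
k=p^{-2},\qquad \gamma=k^{-3},\qquad \eta=p\gamma/4,\qquad
\ell_1=2/p',\qquad \ell=\ell_1\lceil 8\eta^{-1}\ln n\rceil .
\]
Then $k=O(\sqrt{\log n})$, $\eta^{-1}=O(\log^{7/4}n)$, $\ell_1=O(\log^{5/4}n)$ and $\ell=O(\log^4n)$. The round uses the following two subroutines.

\begin{lemma}\label{lem:spread}
From $W$ one can compute in logspace a network $P$ on $V$ with $h(P)=h(W)$. Its nonterminal rows sum to $1$, and its nonzero entries are at least $2^{-3kb}$. Moreover, $P(u,X)\le1-\gamma$ for every nonterminal $u$ and every set $X$ of fewer than $k$ nonterminals.
\end{lemma}

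\begin{lemma}\label{lem:product}
For every constant $c\ge1$ there is an $\cl{FNL}$ function with the following property. It receives $n$ in unary, a random seed of $O(\log^{4/3}n)$ bits, and at most $\log^cn$ nonnegative rational square matrices, of a common order at most $n$ and of total length at most $n^c$. With probability at least $1-n^{-c}$ it outputs $\tilde A\approx_{n^{-c}}A$, where $A$ is the product of the matrices.
\end{lemma}

Let $P$ be the network of Lemma \ref{lem:spread}. Let $R_0$ be a sample of density $p$. Let $R_1$ be the union of $J$ samples of density $p'$, whose hash functions are chosen by Theorem \ref{thm:walk}. These choices take $O(\log n)$ bits of $\sigma$. We keep the vertices in
\begin{equation}\label{eq:R}
R=\{s,t,t'\}\cup R_0\cup R_1\cup\{u: P(u,R_0\cup\{t,t'\})<\eta\}.
\end{equation}

\begin{lemma}\label{lem:sample}
The set $R$ has the following properties.
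\begin{enumerate}
\item[(a)] $P(u,R)\ge\eta$ for every $u\notin R$.
\item[(b)] Any fixed set of $\ell_1$ vertices is disjoint from $R$ with probability at most $n^{-7}$.
\item[(c)] Any fixed $u\notin\{s,t,t'\}$ lies in $R$ with probability at most $10p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eq:R}. By \eqref{eq:cheb}, a sample of density $p'$ misses $\ell_1$ given vertices with probability at most $1/2$. Theorem \ref{thm:walk} now gives (b).

The vertex $u$ lies in $R_0\cup R_1$ with probability at most $2p$. It remains to bound the probability that it lies in the last set of \eqref{eq:R}. This probability is zero if $P(u,\{t,t'\})\ge\gamma/2$, so assume otherwise.

For nonterminals $v$, put $q(v)=\min\{P(u,v),\gamma/k\}$. We claim that $\sum_vq(v)\ge\gamma/2$. This is clear if at least $k$ nonterminals have $P(u,v)\ge\gamma/k$. If fewer do, Lemma \ref{lem:spread} puts mass at least $\gamma$ outside them, and less than half of that amount is on the terminals.

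Thus $Y=\sum_{v\in R_0\setminus\{t,t'\}}q(v)$ has mean at least $p\gamma/2=2\eta$. By \eqref{eq:cheb},
\[
\Pr[Y<\eta]\le\frac{4\gamma/k}{p\gamma/2}=8p .
\]
Since $P(u,R_0)\ge Y$, this proves (c).
\end{proof}

An \emph{excursion} of length $j\ge1$ is a sequence $x_0,\dots,x_j$ with $x_0,x_j\in R$ and $x_1,\dots,x_{j-1}\notin R$. Its weight is $\prod_iP(x_{i-1},x_i)$. For $u,v\in R$, let $Q(u,v)$ be the total weight of the excursions from $u$ to $v$. The walk on $Q$ is the walk on $P$ observed during its visits to $R$. Hence $Q$ is a network and $h(Q)=h(P)$.

Define $Q'$ in the same way, but using only excursions of length at most $\ell$. Individual entries of $Q'$ may be far smaller than those of $Q$. The next lemma shows that the forest sums hardly change.

\begin{lemma}\label{lem:trunc}
With probability at least $1-4n^{-3}$ over $R$, both terminals $a$ satisfy
\[
(1-n^{-3})Z_a(Q)\le Z_a(Q')\le Z_a(Q).
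\]
\end{lemma}

\begin{proof}
The upper bound is clear. If $a$ is unreachable from $s$ in $P$, all three terms vanish. So fix a terminal $a$ that is reachable from $s$. Obtain $P_a$ and $Q_a$ from $P$ and $Q$ by giving the other terminal an edge of weight $1$ to $s$. In both matrices, every vertex can reach $a$.

Fix a nonterminal $u\in V$. Let $g(v)$ be the probability that the walk on $P_a$ from $v$ visits $a$ before $u$, so that $g(a)=1$ and $g(u)=0$. Then
\[
D=\sum_{v\in V}P(u,v)g(v)>0
\]
is the probability that the walk from $u$ reaches $a$ without returning to $u$. Consider the walk from $u$ conditioned on this event. Its first step goes to $y$ with probability $P(u,y)g(y)/D$, and later steps go from $x$ to $y$ with probability $P_a(x,y)g(y)/g(x)$. Its law does not depend on $R$. Let $\varepsilon_u$ be the probability, for a given $R$, that it takes $\ell$ steps without entering $R$. We first show that
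\begin{equation}\label{eq:eps}
\E_R\,\varepsilon_u\le2n^{-7}.
\end{equation}

Suppose that these $\ell$ steps visit at least $\ell_1$ distinct vertices. By Lemma \ref{lem:sample}(b), any fixed trajectory of this kind avoids $R$ with probability at most $n^{-7}$.

Otherwise the walk returns at least $\ell/\ell_1$ times to some vertex $x\notin R$ before entering $R$. Fix $R$. The factors $g(y)/g(x)$ cancel around any closed path. Hence the conditioned walk returns from $x$ to $x$ without entering $R$ with probability no greater than the walk on $P$ does. By Lemma \ref{lem:sample}(a), that probability is at most $1-\eta$. Summing over $x$, this case has probability at most $n(1-\eta)^{\ell/\ell_1}\le n^{-7}$. This proves \eqref{eq:eps}.

Now fix $R$, and choose one of the forests $F$ counted by $Z_a(Q)$, with probability proportional to its weight. Once the new edge to $s$ is added, these are exactly the $\{a\}$-forests of $Q_a$. Let $u\in R$ be a nonterminal. Deleting the edge out of $u$ is a bijection from the $\{a\}$-forests with $F(u)=v$ to the $\{u,a\}$-forests that lead $v$ to $a$. By Theorem \ref{thm:forest}, applied to $Q_a$, the total weight of the latter is proportional to $g(v)$. Also $\sum_{v\in R}Q(u,v)g(v)=D$, by the meaning of $D$. Therefore
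\[
\Pr[F(u)=v]=Q(u,v)g(v)/D .
\]
It follows that
\[
\E_F\left[1-\frac{Q'(u,F(u))}{Q(u,F(u))}\right]
=\frac1D\sum_{v\in R}\bigl(Q(u,v)-Q'(u,v)\bigr)g(v)=\varepsilon_u,
\]
because the middle expression is the probability that the first excursion of the conditioned walk is longer than $\ell$. All the ratios lie in $[0,1]$, so
\[
\frac{Z_a(Q')}{Z_a(Q)}
=\E_F\prod_{u\in R\setminus\{t,t'\}}\frac{Q'(u,F(u))}{Q(u,F(u))}
\ge1-\sum_{u\in V\setminus\{t,t'\}}\varepsilon_u .
\]
By \eqref{eq:eps} and Markov's inequality, the last sum exceeds $n^{-3}$ with probability at most $2n^{-3}$. A union bound over the two terminals finishes the proof.
\end{proof}

We next define the rounding, a floating point version of the one in \cite{SZ99}. Let $d=\lceil10\log n\rceil$ and $\Delta=2^{\lceil5\log n\rceil}$. For integers $e$ and $0\le i<2^d$, define the grid point
\[
\xi_{e2^d+i}=2^e(1+i2^{-d}).
\]
The ratio of consecutive grid points lies between $1+2^{-d-1}$ and $1+2^{-d}$. For a shift $0\le\theta<\Delta$ and a number $x>0$, let $\lfloor x\rfloor_\theta$ be the largest $\xi_j\le x$ with $j\equiv\theta\pmod\Delta$. Put $\lfloor0\rfloor_\theta=0$. This rounding is computable in logspace, and
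\begin{equation}\label{eq:round}
(1-n^{-4})x\le\lfloor x\rfloor_\theta\le x .
\end{equation}

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{$(W,\sigma,\rho)$}
\KwOut{a matrix on a subset of the vertices of $W$}
compute $P$ from $W$ by Lemma \ref{lem:spread}\;
read $R_0$, $R_1$ and $\theta$ from disjoint parts of $\sigma$\;
compute $R$ by \eqref{eq:R}\;
compute an approximation $\tilde Q$ of $Q'$ by Lemma \ref{lem:product}, with seed $\rho$\;
\Return $2^{3kb\ell+d+1}\lfloor\tilde Q\rfloor_\theta$\;
\caption{The function $\Reduce$}\label{alg:reduce}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:round}]
The function is given in Algorithm \ref{alg:reduce}. Let $P_R$ be $P$ with the row of each vertex in $R$ replaced by the corresponding row of the identity matrix. Then $Q'$ is the restriction of $P\cdot P_R^{\ell-1}$ to $R\times R$. So Lemma \ref{lem:product} applies, with a sufficiently large constant $c\ge11$. The algorithm is a composition of a constant number of $\cl{FNL}$ functions. Define
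\[
W^\sigma=2^{3kb\ell+d+1}\lfloor Q'\rfloor_\theta .
\]
Part (i) follows from Lemma \ref{lem:sample}(c), as $10p\le(\log n)^{-1/5}$ for large $n$.

Every nonzero entry of $Q'$ lies in $[2^{-3kb\ell},1]$. After rounding, it is a grid point in $[2^{-3kb\ell-1},1]$. Thus the entries of $W^\sigma$ are integers of at most $3kb\ell+d+2=O(b\log^{4.5}n)$ bits, which is within the bound in (ii).

Suppose that $R$ satisfies the conclusion of Lemma \ref{lem:trunc}. A forest has fewer than $n$ edges, so \eqref{eq:round} gives
\[
(1-2n^{-3})Z_a(Q)\le Z_a(\lfloor Q'\rfloor_\theta)\le Z_a(Q)
\]
for both terminals. Hence $W^\sigma$ is a network, and \eqref{eq:ratio} gives $h(W^\sigma)\approx_{n^{-2}}h(Q)=h(W)$.

For a nonzero entry $x$ of $Q'$, the interval $[(1-n^{-11})x,(1+n^{-11})x]$ contains at most one grid point. So $\lfloor\cdot\rfloor_\theta$ is constant on that interval for all but at most one shift $\theta$. Since $\theta$ is independent of $Q'$, this holds for all entries at once with probability at least $1-n^2/\Delta\ge1-n^{-3}$. In that case the algorithm outputs $W^\sigma$ whenever $\tilde Q\approx_{n^{-11}}Q'$, which has probability at least $1-n^{-11}$ over $\rho$.

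We have excluded a fraction at most $5n^{-3}\le n^{-2}$ of the strings $\sigma$. This proves (ii).
\end{proof}

\subsection{Removing small traps}\label{sec:traps}

We replace a step from $u$ by a jump out of a small set around $u$. The sets are grown in such a way that they have very short descriptions.

\begin{proof}[Proof of Lemma \ref{lem:spread}]
Fix a nonterminal $u$ and put $T_1=\{u\}$. Given a set $T_i$ of nonterminals, run the walk on $W$ from $u$ until it leaves $T_i$, as it does with probability $1$. Breaking ties by vertex name, define the following.
\begin{itemize}
\item $\mu_i$ is the distribution of the first vertex outside $T_i$.
\item $x_i$ is the vertex of $T_i$ from which the walk is most likely to leave.
\item $y_i$ is the vertex outside $T_i$ that maximizes $W(x_i,y_i)$.
\end{itemize}
Stop if $i=k$ or if $y_i$ is a terminal. Otherwise continue with $T_{i+1}=T_i\cup\{y_i\}$. Let row $u$ of $P$ be the average of the distributions $\mu_i$ obtained.

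The contribution of $\mu_1$ ensures that $P(u,v)>0$ whenever $v\ne u$ and $W(u,v)>0$. So $P$ is a network. Let $H(v)$ be the probability that the walk on $W$ from $v$ ends at $t$. The strong Markov property gives $H(u)=\sum_v\mu_i(v)H(v)$ for each $i$, and hence $H(u)=\sum_vP(u,v)H(v)$. The walk on $P$ ends with probability $1$, and $H(t)=1$ and $H(t')=0$. Therefore $h(P)=H(s)=h(W)$.

If $\mu_i(v)>0$, then it is at least the probability of some path with at most $k$ edges, and so at least $(n2^b)^{-k}\ge2^{-2kb}$. Thus the nonzero entries of $P$ are at least $2^{-2kb}/k\ge2^{-3kb}$.

Let $X$ be a set of fewer than $k$ nonterminals. Either the $y_i$ are $k$ distinct vertices or the last of them is a terminal, so $y_i\notin X$ for some $i$. The walk leaves $T_i$ from $x_i$ with probability at least $1/k$. Given this event, it chooses a vertex outside $T_i$ in proportion to $W(x_i,\cdot)$. No such vertex outweighs $y_i$, so the choice lies in $X$ with probability at most $|X|/(|X|+1)\le1-1/k$. Hence $\mu_i(V\setminus X)\ge k^{-2}$, and $P(u,V\setminus X)\ge k^{-3}=\gamma$.

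It remains to bound the space. The vertex $y_i$ is among the $k+1$ heaviest out-neighbours of $x_i$. We record only its rank among them and the position of $x_i$ in the list $u,y_1,\dots,y_{i-1}$. All the records together take $O(k\log k)=o(\log n)$ bits. The name of any member of $T_i$ can be recovered by following the records from $u$, holding one name at a time.

Let $M$ be the transition matrix of the walk, and let $G$ be the inverse of the restriction of $I-M$ to $T_i\times T_i$. The walk leaves $T_i$ along the edge $(x,y)$ with probability $G(u,x)M(x,y)$. By Cramer's rule, $G(u,x)$ is a ratio of determinants of order at most $k$. Each is a signed sum of at most $k!\le n$ products, so it can be computed exactly in logspace. This gives $\mu_i$, $x_i$ and $y_i$ from the stored records, and the same work space serves for every $i$.
\end{proof}

\subsection{Multiplying a few matrices}\label{sec:product}

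A randomized procedure that uses $w$ uniform elements of $\mathrm{GF}(2^m)$ can be repeated $2^m$ times using only $2w$ such elements $\alpha_i,\beta_i$. Trial number $\tau\in\mathrm{GF}(2^m)$ uses $(\alpha_i\tau+\beta_i)_{i\le w}$. These trials are pairwise independent, and their random bits are computable in logspace from the seed. We use this construction twice.

\begin{proof}[Proof of Lemma \ref{lem:product}]
Let $K=\lfloor\log^{1/3}n\rfloor$. It is enough to prove the lemma, for every constant $c$, when there are exactly $K$ matrices. Indeed, after padding with identity matrices, a product of $\log^cn$ matrices can be arranged as a $K$-ary tree of constant depth. Use an independent seed for each level. Choose the constant for each level, in turn, to be at least $c+1$ and to cover the length of its inputs. There are only polylogarithmically many products, so the total relative error and the total failure probability are both at most $n^{-c}$.

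So let the matrices be $A_1,\dots,A_K$, and put $m=\lceil(3c+10)\log n\rceil$. Fix a column $y$ and define
\[
z_j(v)=(A_{j+1}\cdots A_K)(v,y)\qquad(0\le j\le K).
\]
In particular, $z_K$ is the indicator function of $y$. We must approximate $z_0$.

\medskip\noindent\emph{Crude estimates.}
Choose independent hash functions $f_1,\dots,f_K$, and put $\omega_i(x)=2^m/f_i(x)$. Then $\E\,\omega_i(x)\le1+m$. Give a step from $x$ to $x'$ at time $i$ the weight $A_i(x,x')\omega_i(x')$, rounded down to a power of two if it is positive. Let $\Phi_j(v)$ be the largest product of step weights over all paths $v=v_j,v_{j+1},\dots,v_K=y$, and let $\Phi_K=z_K$.

The exponents are integers of absolute value $n^{O(1)}$. A nondeterministic logspace machine can therefore test whether $\Phi_j(v)\ge2^e$, by guessing a path and adding exponents. So the table $\Phi$ is computable in $\cl{FNL}$. With $\Gamma=(\log n)^{2K}$, we claim that
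\begin{equation}\label{eq:crude}
\Pr\bigl[z_j(v)/\Gamma\le\Phi_j(v)\le\Gamma z_j(v)\bigr]\ge4/5 .
\end{equation}
This is trivial if $z_j(v)=0$, so suppose that $z_j(v)>0$.

The maximum over paths is at most the sum. As the $f_i$ are independent, $\E\,\Phi_j(v)\le(1+m)^Kz_j(v)\le\Gamma z_j(v)/10$. So the upper bound fails with probability at most $1/10$.

For the lower bound, put $\lambda=10K+1$ and build a path from $v_j=v$ one step at a time. Suppose that $v_{i-1}$ has been chosen using only the earlier hash functions, and that $z_{i-1}(v_{i-1})>0$. Then
\[
q(x)=A_i(v_{i-1},x)\,z_i(x)/z_{i-1}(v_{i-1})
\]
is a probability distribution that is independent of $f_i$. Let $v_i$ be the first $x$ with $f_i(x)\le\lambda q(x)2^m$. Such an $x$ certainly exists if some $q(x)\ge1/\lambda$. Otherwise the expected number of such $x$ is at least $\lambda-n2^{-m}\ge10K$, and by \eqref{eq:cheb} there is none with probability at most $1/(10K)$.

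With probability at least $9/10$, then, every step succeeds and satisfies $q(v_i)\omega_i(v_i)\ge1/\lambda$. The path ends at $y$, since $z_K(v_K)>0$. When we multiply these inequalities, the $z_i$ telescope. Allowing for the rounding, we get $\Phi_j(v)\ge z_j(v)/(2\lambda)^K\ge z_j(v)/\Gamma$. This proves \eqref{eq:crude}.

Let $\phi_j(v)$ be the median of $\Phi_j(v)$ over $2^m$ pairwise independent trials. By Chebyshev's inequality, it violates the bounds in \eqref{eq:crude} with probability at most $3\cdot2^{-m}$. So, except with probability $3n^32^{-m}$,
\begin{equation}\label{eq:phi}
z_j(v)/\Gamma\le\phi_j(v)\le\Gamma z_j(v)\qquad\text{for all }y,\ j\text{ and }v .
\end{equation}
From now on assume \eqref{eq:phi}. If it fails and causes a division by zero below, the algorithm outputs $0$.

\medskip\noindent\emph{Accurate estimates.}
If $\phi_0(v)=0$, output $0$, which is correct. Otherwise take a random path from $v_0=v$, choosing $v_i=x$ with probability
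\[
q_i(v_{i-1},x)=\frac{A_i(v_{i-1},x)\phi_i(x)}{\sum_{x'}A_i(v_{i-1},x')\phi_i(x')}
\ \ge\ \Gamma^{-2}\,\frac{A_i(v_{i-1},x)z_i(x)}{z_{i-1}(v_{i-1})}.
\]
The possible outcomes are exactly the paths of positive weight from $v$ to $y$. Hence
\[
Y=\prod_{i=1}^K\frac{A_i(v_{i-1},v_i)}{q_i(v_{i-1},v_i)}
\]
has expectation $z_0(v)$. The lower bound on $q_i$ telescopes to give
\[
0\le Y\le\Gamma^{2K}z_0(v)\le n\,z_0(v),
\]
because $\log\Gamma^{2K}=4K^2\log\log n\le\log n$. This inequality is the reason for our choice of $K$.

To sample a step, compare a uniform multiple of $2^{-m}$ in $[0,1)$ with the partial sums of $q_i(v_{i-1},\cdot)$. This never selects an outcome of probability zero, and it changes the distribution of the step by at most $n2^{-m}$ in total variation. So $\E Y$ changes by at most $Kn^22^{-m}z_0(v)\le n^{-c}z_0(v)/2$.

Output the average of $Y$ over $2^m$ pairwise independent trials, generated from a fresh part of the seed. Its variance is at most $n^22^{-m}z_0(v)^2$. It therefore differs from its mean by more than $n^{-c}z_0(v)/2$ with probability at most $4n^{2c+2}2^{-m}$. Over both phases and all entries, the failure probability is at most
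\[
(3n^3+4n^{2c+4})\,2^{-m}\le n^{-c}.
\]

Given the table $\phi$, the $i$-th vertex of a trial is found in logspace by replaying the trial and keeping only the current vertex. The remaining operations are medians and iterated sums and products of rationals. So the whole function is in $\cl{FNL}$. The two phases use $4K$ and $2K$ field elements, which is $O(\log^{4/3}n)$ bits in all.
\end{proof}

This completes the proof of Theorems \ref{thm:main} and \ref{thm:hit}. We close with two consequences. Recall that $\#\cl{L}$ consists of the functions counting the accepting paths of polynomial time nondeterministic logspace machines, and that $\cl{PostBPL}$ is bounded error, polynomial time probabilistic logspace with postselection.

\begin{corollary}\label{cor:count}
For every constant $c$, every function in $\#\cl{L}$ can be approximated to relative error $n^{-c}$, on inputs of length $n$, in nondeterministic space $O(\log^2n/\log\log n)$. Also, $\cl{PostBPL}\subseteq\cl{NSPACE}(\log^2n/\log\log n)$.
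\end{corollary}

\begin{proof}
The value of the function is the number of paths from $s$ to $t$ in a logspace computable layered graph of out-degree at most two, in which all such paths have the same length $L$. Give each edge probability $1/2$ and send the remaining probability to a dead state. The number of paths is $2^L$ times the probability of visiting $t$, so Theorem \ref{thm:hit} applies. For the second statement, a machine with unlimited time simulates postselection by restarting \cite{LNY21}, so Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
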